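\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{{\normalfont\alph{enumi}.}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Wedge}{{\textstyle\bigwedge^2}}

\title{A Runge approximation theorem for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

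\begin{abstract}
Runge theorems for maps from a compact Riemann surface to a compact manifold are usually proved by grafting rational curves that move freely. On a K3 surface every rational curve is rigid. This article shows that Runge's theorem nevertheless holds for almost all projective K3 surfaces, and determines exactly for which. Every holomorphic map from a neighbourhood of a compact subset of $\CP^1$ to a K3 surface $X$ is a uniform limit on that set of holomorphic maps $\CP^1\to X$ if and only if $X$ is projective and the periods of its holomorphic $2$-form are dense in $\C$. The same holds for a source of any genus, after an arbitrarily small (and unavoidable) change of its complex structure. In particular, on these surfaces every holomorphic disc is a limit of rational curves, and rational curves are dense in every jet space.
\end{abstract}

\section{Introduction}

Gournay \cite{Gou} studied Runge approximation for maps between compact manifolds, with a source of complex dimension one, under a hypothesis that supplies many unobstructed spheres in the target. Here the problem is solved for K3 surfaces. These contain at most countably many rational curves, none of which can be deformed.

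\subsection{Problem, assumption and result}

{\bf Basic concepts.} A K3 surface is a simply connected compact complex surface $X$ with a nowhere vanishing holomorphic $2$-form $\Omega$. Write $\Lambda=H_2(X,\Z)\simeq H^2(X,\Z)$, a unimodular lattice of signature $(3,19)$. The \emph{group of periods} and the \emph{period plane} are
\[
\Gamma=\Big\{\Omega\cdot\beta=\int_\beta\Omega \;\Big|\; \beta\in\Lambda\Big\}\subset\C,
\qquad
P=\R\,\mathrm{Re}\,\Omega\oplus\R\,\mathrm{Im}\,\Omega\subset\Lambda_\R .
\]
The kernel of $\Lambda\to\Gamma$ is the N\'eron--Severi group $\NS$. General facts on K3 surfaces are taken from \cite{Huy}. Throughout, $(\Sigma,j)$ is a connected compact Riemann surface.

\smallskip
{\bf Problem.} Let $K\subsetneq\Sigma$ be compact and let $f$ be a holomorphic map from a neighbourhood of $K$ to $X$. Is $f$ a uniform limit on $K$ of holomorphic maps defined on all of $\Sigma$? As $X$ is simply connected, there is no topological obstruction.

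\smallskip
{\bf Assumption.} Say that $X$ has \emph{dense periods} if $\Gamma$ is dense in $\C$. A subgroup of $\C$ fails to be dense exactly when some non-zero $\R$-linear form takes integer values on it. So $X$ has dense periods if and only if $P$ contains no non-zero rational vector.

\begin{theorem}\label{main}
For a K3 surface $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is projective and has dense periods.
\item For every compact $K\subsetneq\CP^1$, every holomorphic map $f$ from a neighbourhood of $K$ to $X$ is a uniform limit on $K$ of holomorphic maps $\CP^1\to X$.
\item For every $(\Sigma,j)$, every compact $K\subsetneq\Sigma$ and every holomorphic map $f$ from a neighbourhood of $K$ to $X$, there are complex structures $j_n\to j$ on $\Sigma$ and holomorphic immersions $h_n:(\Sigma,j_n)\to X$ which converge to $f$ uniformly on $K$.
\end{enumerate}
\end{theorem}

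The substance is a $\Rightarrow$ c, which occupies sections \ref{s2} and \ref{s3}. For c $\Rightarrow$ b, enlarge $K$ slightly and compose $h_n$ with the conformal map $(\CP^1,j)\to(\CP^1,j_n)$ fixing three given points; these maps tend to the identity. The maps in b can thus be taken to be immersions. The implication b $\Rightarrow$ a is proposition \ref{necessary}.

\smallskip
{\bf Related works.} The method of \cite{Gou}, which follows ideas of Donaldson and Taubes, is to graft spheres onto a smooth extension of $f$. For projective targets its natural range is that of rationally connected manifolds. There, after the work of Benoist and Wittenberg \cite{BW} and of Alarc\'on and Forstneri\v c \cite{AF}, algebraic approximation with interpolation has been established by Du, Guo and Xie \cite{DGX}. When interpolation is required, rational connectedness is also necessary \cite[Proposition 1.7]{FL}. Theorem \ref{main} shows that approximation by rational curves can hold for targets which are not even uniruled.

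Every projective K3 surface contains infinitely many rational curves; the last cases were settled by Chen, Gounelas and Liedtke \cite{CGL}. Chen and Lewis \cite{CL} expected these curves to be dense in the classical topology. They proved it outside an unspecified meagre subset of each moduli space, together with the density of \emph{elliptic} curves in the first jet space. Baltes \cite{Bal} obtained the density of rational curves on elliptic K3 surfaces. Approximation by transcendental maps is better understood: Kummer and elliptic K3 surfaces are Oka-1 \cite{AF}, Oka K3 surfaces are dense in moduli \cite{XZ}, and the preprint \cite{OAI} shows that every K3 surface is Oka. These Oka properties concern Stein sources and do not produce compact curves.

The closest work in method is \cite{OAI}. It sews infinite chains of annuli, uses two transverse families of complete curves, and carries them to a given surface by Ratner's theorem. The last idea is due to Verbitsky \cite{Ver}, and was used in \cite{KLV} and \cite{XZ}. Smoothing reducible rational curves by deforming the surface is classical, see \cite{BHT}. Two further ingredients are introduced here: chains that \emph{close up} for a dense set of parameters, and a way to cancel their homology classes exactly. No result of \cite{Gou}, \cite{DGX} or \cite{OAI} is used.

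\subsection{Examples and applications}

{\bf Examples.} The period domain of K3 surfaces with a given polarization has real dimension $38$. The planes containing a given rational vector form a submanifold of real dimension $19$. So, in every degree, the theorem gives approximation outside an explicit countable union of submanifolds of half the dimension. No elliptic fibration or automorphism is needed, and the Picard number may be $1$. The surfaces of Picard number $20$ are among the exceptions.

\smallskip
{\bf Applications.} The second item below confirms the expectation of Chen and Lewis for all surfaces with dense periods, and extends it to jets of any order.

\begin{corollary}\label{cor}
Let $X$ be a projective K3 surface with dense periods.
\begin{enumerate}
\item Every holomorphic disc and every entire curve in $X$ is a locally uniform limit of holomorphic immersions $\CP^1\to X$.
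\item For every $k\geq0$, the $k$-jets of rational curves are dense, in the classical topology, in the space of $k$-jets of holomorphic germs $(\C,0)\to X$.
\item If a neighbourhood of the compact set $K\subset\Sigma$ embeds holomorphically in $\C$, then every map to $X$ which is holomorphic near $K$ is a uniform limit on $K$ of holomorphic maps $(\Sigma,j)\to X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item follows by exhaustion, and the second from Cauchy's estimates. For the third, write $f=g\circ\iota$ with $\iota$ the embedding. Approximate $g$ near $\iota(K)$ using theorem \ref{main}, then approximate $\iota$ by a meromorphic function on $\Sigma$ using the classical Runge theorem.
\end{proof}

{\bf On the hypothesis.} Neither part of the hypothesis can be dropped.

\begin{proposition}\label{necessary}
In theorem \ref{main}, b implies a.
\end{proposition}

\begin{proof}
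By b there are infinitely many rational curves. A non-projective K3 surface has only finitely many: either $\NS$ is negative definite, or all curves lie in the fibres of an elliptic fibration \cite[Chapter 17]{Huy}. So $X$ is projective.

Take a coordinate ball in which $\Omega=dx\wedge dy$. For a fixed small $\epsilon$ and any small enough $a\in\C$, the map $f(z)=(\epsilon z,a/(\epsilon z))$ sends a closed annulus $K$ around the unit circle into this ball. If $h:\CP^1\to X$ is close to $f$ on $K$, the loop $h|_{S^1}$ bounds a disc in the ball on which the integral of $\Omega$ is close to $-2\pi ia$. The same loop bounds a holomorphic disc, on which $\Omega$ vanishes. Hence the closure of $\Gamma$ contains a neighbourhood of $0$.
\end{proof}

This argument uses an annulus. Whether \emph{discs} can be approximated by rational curves when the periods are not dense is left open. The change of complex structure in the theorem is also unavoidable.

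\begin{proposition}
If $(\Sigma,j)$ is very general of genus $g\geq2$, there are $K$ and $f$ such that $f$ is not a limit on $K$ of holomorphic maps from $(\Sigma,j)$ to the projective K3 surface $X$.
\end{proposition}

\begin{proof}
Curves of geometric genus $g$ in $X$ form countably many families, of dimension at most $g<3g-3$ \cite{DS}. A very general $\Sigma$ has no map of degree $>1$ to a curve of positive genus. So every holomorphic $h:\Sigma\to X$ factors through a map $\phi:\Sigma\to\CP^1$.

Let $K$ be the complement of an open disc, and let $f$ be an immersion with normal crossings into a coordinate ball. If $h$ is close to $f$, then on a slightly smaller domain $h$ is an immersion with finitely many double points. There $\phi$ is open and injective off a finite set, hence injective. This is impossible on a domain of genus $g$.
\end{proof}

\subsection{Sketch of the proof}

The integral of $\Omega$ over a $2$-chain will be called its \emph{area}. It is a complex number, and holomorphic curves have area $0$. The \emph{action} of a loop is the area of a disc that it bounds, taken in $\C/\Gamma$.

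\smallskip
{\bf The linearization.} An immersed real surface in $X$ is a complex curve exactly when $\Omega$ vanishes on it. The linearization of this equation is $\bar\partial$ acting on $(1,0)$-forms, and its cokernel is one-dimensional. So an approximate solution can be corrected provided its total area is \emph{exactly} $0$.

\smallskip
{\bf The approximate solution.} Free rational curves are replaced by \emph{bands}. These are symplectic maps $\Phi:\Delta\times\C^*\to X$, where $\Delta$ is a disc. For the bands built here, $\Phi(t(z),\xi(z))$ remains holomorphic when $\xi$ has simple zeros and poles, as long as the values of $t$ at these points lie in certain dense subsets of $\Delta$. The classical Runge theorem then lets one pass, across a thin annulus, from any loop $\Phi(t,\xi)$ to any loop $\Phi(t,\xi')$. With two bands that cross each other, a few such annuli close any hole.

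\smallskip
{\bf The bands.} By Ratner's theorem, $X$ is a small deformation of a fixed Kummer surface. Consider an infinite chain of smooth rational curves on the latter. In $X$ these curves acquire small periods, and the chain smooths into a family of cylinders with one parameter $t$. The $j$-th neck has size $t-t_j$, where $t_j$ is a partial sum of the periods. At $t=t_j$ the neck pinches and the cylinder closes up. The chain is chosen so that the $t_j$ are dense in $\Delta$.

\smallskip
{\bf Projectivity.} Each zero or pole adds a piece of the chain to the homology class, and these pieces all point roughly in one direction of $\Lambda/\NS$. To cancel them, $X$ is realized near the Kummer surface in several ways, with directions that sum to zero. An ample class is what makes this possible.

\section{Chains of rational curves}\label{s2}

This section constructs the bands. All that is needed later is collected in proposition \ref{bands}.

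\subsection{A configuration on a Kummer surface}

Let $E$ be an elliptic curve and let $X_0$ be the minimal resolution of $(E\times E)/\pm1$. Let $\cX=(X_s)$ be a holomorphic family of deformations of $X_0$ over a ball, with $2$-forms $\Omega_s$. By the local Torelli theorem it can be chosen so that the classes $[\Omega_s]$ fill a neighbourhood of $[\Omega_0]$ in the cone of isotropic vectors of $H^2(X_0,\C)$.

The next lemma is standard. It will also be used for a single surface, without the parameter $s$.

\begin{lemma}\label{tube}
Let $u$ be a holomorphic map from an open Riemann surface $S$ to $X_0$. For $z$ near a given compact subset of $S$, and for $x\in\C^2$ and $s$ small, there is $H_s(z,x)\in X_s$, holomorphic in all variables and locally biholomorphic in $x$, with $H_0(z,0)=u(z)$.
\end{lemma}

\begin{proof}
The graph of $u$ has a Stein neighbourhood in $S\times\cX$ \cite{Siu}, and $u^*TX_0$ is trivial. By Cartan's theorem B, a frame of it extends to vector fields tangent to the surfaces $\{z\}\times X_s$. Likewise, the coordinate fields of the base lift to fields tangent to the $\{z\}\times\cX$. Compose their flows.
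\end{proof}

Such an $H$ will be called a \emph{tube} along $u$.

For $2$-torsion points $a,b\in E$, let $A_{ab}\subset X_0$ be the exceptional curve over $(a,b)$. Let $B_a$, $C_b$ and $D$ be the curves coming from $\{a\}\times E$, from $E\times\{b\}$ and from the diagonal. These $25$ smooth rational curves form a nodal curve $\cC$, whose nodes are the points $A_{ab}\cap B_a$, $A_{ab}\cap C_b$ and $A_{aa}\cap D$.

\begin{definition}
A \emph{passage} $(R,p,q)$ is a component $R$ of $\cC$ with two distinct nodes $p,q\in R$. Its \emph{interior} is $R\smallsetminus\{p,q\}$. The passage $(R',p',q')$ may follow $(R,p,q)$ if $p'=q$ and $R'\neq R$. A \emph{walk} is a sequence of passages, each of which may follow the previous one.
\end{definition}

Each node lies on a component carrying four nodes. Hence every point of $\cC$ is interior to some passage.

Any passage can be joined to any other by a walk. Indeed, walks that avoid the nodes of $D$ are non-backtracking paths in the complete bipartite graph with vertices $B_a,C_b$ and edges $A_{ab}$. Such paths join any two oriented edges of that graph, and every other passage can be continued into the graph in both directions.

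Fix a passage $\pi$ through $A_{00}$ with ends on $B_0$ and $C_0$, and a passage $\pi'$ through $D$ with neither end on $A_{00}$. Their interiors cross transversally at $A_{00}\cap D$. A \emph{letter} is a finite walk that starts with $\pi$ and may be followed by $\pi$. Letters can be concatenated freely. The \emph{class} of a letter is the sum of the classes of its curves.

\begin{lemma}\label{letters}
There are finitely many letters, with classes $\beta_1,\dots,\beta_k$, such that:
\begin{enumerate}
\item the first letter contains every passage;
\item the lattice $\Lambda_0=\sum\Z\beta_i$ is non-degenerate, has rank at least $4$ and contains a primitive isotropic vector of $H^2(X_0,\Z)$;
\item $\kappa=\sum\beta_i$ lies in the positive cone of $X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first letter exists by the preceding remarks. For pairs $I,J$ of $2$-torsion points, the curves $B_a,C_b,A_{ab}$ with $a\in I$, $b\in J$ form a cycle of eight curves, whose class $O_{IJ}$ is isotropic. Include two letters that differ by one turn around this cycle, so that $O_{IJ}\in\Lambda_0$. One has
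\[
O_{IJ}\cdot A_{ab}=\tfrac12\big(1-\chi_I(a)\chi_J(b)\big),
\]
where $\chi_I$ equals $1$ on $I$ and $-1$ elsewhere. So the $O_{IJ}$ are primitive and span a lattice of rank at least $10$.

The class of a letter is nef. To see this, read the letter cyclically. Each occurrence of a curve $R$ is flanked by two occurrences of curves meeting $R$, and no occurrence flanks $R$ on both sides. Since the nef classes $\beta_i$ are not all proportional, the Hodge index theorem gives $\kappa^2>0$. It then also gives the non-degeneracy of $\Lambda_0$.
\end{proof}

These letters are now fixed, and $L$ denotes the length of the first one. Any point can be pushed towards $\cC$ along a disc.

\begin{lemma}\label{discs}
Let $W$ be an open neighbourhood of $\cC$ in $\cX$. For all small $s$, each point of $X_s$ lies in a coordinate ball $V$ that admits a holomorphic map $\Theta:V\times\{|\zeta|\leq1\}\to X_s$ with the following properties: $\Theta(y,0)=y$, and each loop $\Theta(y,\cdot)|_{S^1}$ lies in $W\cap X_s$ and is contractible there.
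\end{lemma}

\begin{proof}
It is enough to find one such disc in $X_0$ centred at each point of $X_0$. A tube along it gives $\Theta$ for nearby points and small $s$, and compactness concludes.

At a point of $\cC$, take the constant disc. Any other point comes from some $(u_0,v_0)\in E\times E$ with $2u_0\neq0$. Choose $\mu\in\C$ such that $\mu\wp'(u_0)$ represents $v_0$. The map $u\mapsto(u,\mu\wp'(u))$ from $E\smallsetminus\{0\}$ to $E\times E$ is odd. It therefore defines a holomorphic section, over $\C$, of the fibration $X_0\to\CP^1$ given by $(u,v)\mapsto\wp(u)$. This section passes through the given point.

The fibre over $\infty$ is the tree of spheres $B_0\cup\bigcup_bA_{0b}$, and it has a simply connected neighbourhood in $W\cap X_0$. Restrict the section to a large disc centred at $\wp(u_0)$.
\end{proof}

\subsection{Smoothing an infinite chain}

Let $\Delta=\{|t|<\delta\}$, and let $\theta=t\,d\xi/(2\pi i\xi)$ on $\Delta\times\C^*$.

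\begin{definition}
A \emph{band} in $(X,\Omega)$ is a holomorphic map $\Phi:\Delta\times\C^*\to X$ such that $\Phi^*\Omega=d\theta$, and such that the action of $\Phi\circ\ell$ is $\oint_\ell\theta$ modulo $\Gamma$ for every loop $\ell$. A point $\tau\in\Delta$ is a \emph{removable zero} of $\Phi$ if $(t,\eta)\mapsto\Phi(t,(t-\tau)\eta)$ extends holomorphically to $\Delta\times\C^*$. It is a \emph{removable pole} if $(t,\eta)\mapsto\Phi(t,\eta/(t-\tau))$ does.
\end{definition}

A band is a local biholomorphism. Given $s$ and a walk $(\pi_j)_{j\in\Z}$ with curves $R_j$, define numbers $t_j$ by
\[
t_0=0,\qquad t_{j+1}=t_j+\Omega_s\cdot R_j .
\]

\begin{proposition}\label{chain}
There is $\delta>0$ such that, for all small $s$ and all walks with $\sup_j|t_j|\leq2\delta$, there are bands $\Phi_j$ in $(X_s,\Omega_s)$, $j\in\Z$, with the following properties.
\begin{enumerate}
\item $\Phi_{j-1}(t,\xi)=\Phi_j(t,c_j(t)\xi)$ for $t\neq t_j$, where $c_j$ is the product of $t-t_j$ and a nowhere vanishing holomorphic function on $\Delta$.
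\item If $t_i\in\Delta$, then $t_i$ is a removable pole of $\Phi_j$ when $i>j$, and a removable zero when $i\leq j$.
\item If $\pi_0=\pi$ and $\pi_j=\pi'$, there are holomorphic $\xi_1,\xi_2:\Delta^2\to\C^*$ with $\Phi_0(t,\xi_1(t,y))=\Phi_j(y,\xi_2(t,y))$.
\item If $(\pi_0,\dots,\pi_{L-1})$ is the first letter, the images of $\Phi_0,\dots,\Phi_{L-1}$ cover $W\cap X_s$. Here $W$ is an open neighbourhood of $\cC$ in $\cX$ that depends neither on $s$ nor on the walk.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it The equations.} For each passage $(R,p,q)$, fix a coordinate $\xi$ on $R$ with $\xi(p)=0$ and $\xi(q)=\infty$. For each pair of consecutive passages, fix coordinates $(\zeta,\eta)$ on a bidisc around their common node, in which the first curve is $\xi\mapsto(1/\xi,0)$ and the second is $\xi\mapsto(0,\xi)$. Extend these coordinates holomorphically to the $X_s$. Fix a small $r>0$ and, for each passage, a tube over the annulus $\{r\leq|\xi|\leq1/r\}$. Only finitely many choices have been made, so all constants below are independent of the walk.

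The $j$-th node is the one between $R_{j-1}$ and $R_j$, and $H^j$ is the tube of $\pi_j$. The unknown with index $j$ is $v_j=(x_j,f_j,g_j,c_j,\lambda_j)$, where $c_j,\lambda_j\in\C$ and the other entries are $\C^2$-valued functions. The function $x_j$ is defined on the annulus, $f_j$ and $g_j$ are defined on the closed disc of radius $2r$, and $g_j(0)=0$. All functions are continuous, holomorphic in the interior, and measured in the sup norm. As in \cite{RS}, the neck $\{\zeta\eta=c_j\}$ is mapped into the $j$-th chart by a sum of functions of one variable:
\[
U_j(\zeta,\eta)=(\zeta,\eta)+f_j(\zeta)+g_j(\eta).
\]
Let $\gamma_j$ be the loop $U_j(c_j/\xi,\xi)$, $|\xi|=3r/2$. Given a small bounded sequence $(\alpha_j)$, consider the following equations, the first two being read in the charts:
\begin{align}
U_j(c_j/\xi,\xi)-H^j_s(\xi,x_j(\xi))-\lambda_j(1/\xi,0)&=0 &&\text{for } r\leq|\xi|\leq2r,\label{e1}\\
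U_{j+1}(1/\xi,c_{j+1}\xi)-H^j_s(\xi,x_j(\xi))&=0 &&\text{for } r\leq|1/\xi|\leq2r,\label{e2}\\
\text{area of a disc in the $j$-th chart bounded by $\gamma_j$}&=\alpha_j.\label{e3}
\end{align}
When $|c_j|<r^2$, the arguments $c_j/\xi$ and $c_j\xi$ that occur have modulus less than $r$. So the left-hand sides define a holomorphic map $\mathcal F(v,s)$ between $\ell^\infty$-products of Banach spaces. It is uniformly bounded near $0$, and $\mathcal F(0,0)=0$.

\smallskip
{\it The linearization.} Write $\Omega_0=\rho_j\,d\zeta\wedge d\eta$ at the $j$-th node. The left-hand side of \eqref{e3} vanishes when $c_j=0$, for then $\gamma_j$ bounds a holomorphic disc. Its derivative in $c_j$ at the origin is $2\pi i\rho_j$, by the residue theorem. So it has the form
\begin{equation}\label{unit}
c_j\big(2\pi i\rho_j+O(\|v\|+|s|)\big),
\end{equation}
with a holomorphic second factor. In particular, the linearization of \eqref{e3} determines $\dot c_j$.

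Once the $\dot c_j$ are known, the linearization of \eqref{e1} and \eqref{e2} is a Cousin problem for $TX_0|_{R_j}$, relative to the covering of $R_j$ by the annulus and two discs. The normal bundle of $R_j$ has degree $-2$. So $H^1(R_j,TX_0)$ is a line, generated by the cocycle $(1/\xi,0)$. Thanks to $\dot\lambda_j$, the problem has a bounded linear solution on each $R_j$ separately.

It remains to make the two sections that meet at a node take the same value there, namely $\dot f_j(0)$. On $R_j$ one may add multiples of the vector fields $\partial_\xi$ and $\xi^2\partial_\xi$. Each of these vanishes at exactly one end of the passage. As the two branches at a node are transverse, this corrects each node without affecting the others.

Thus $\partial_v\mathcal F(0,0)$ has a uniformly bounded right inverse $T$. It is local: $(Tw)_j$ depends only on the $w_i$ with $|i-j|$ less than a constant.

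\smallskip
{\it The solution.} For $s$ and $\alpha$ small, the map $w\mapsto w-\mathcal F(Tw,s)+(0,0,\alpha)$ is a $\frac12$-contraction of a small ball. Its fixed point gives a solution $v=Tw$, holomorphic in $\alpha$, with $\|v\|\leq C(|s|+\|\alpha\|)$. The $j$-th entry of the $n$-th iterate of $0$ involves only the $\alpha_i$ with $|i-j|\leq Cn$. Replacing the other $\alpha_i$ by $0$ therefore shows that, for all $n$,
\begin{equation}\label{local}
\|v_j\|\leq C\Big(|s|+\max_{|i-j|\leq Cn}|\alpha_i|+2^{-n}\Big).
\end{equation}

Now take $\alpha_j=t-t_j$ with $t\in\Delta$, which is allowed when $\delta$ is small. I claim that $\lambda_j=0$. The class of $R_j$ is represented by a cycle with four parts:
\begin{itemize}
\item a disc in the $j$-th chart bounded by $\gamma_j$, of area $\alpha_j$;
\item the straight cylinder from $\gamma_j$ to $\gamma_j-\lambda_j(1/\xi,0)$;
\item a holomorphic annulus $H^j_s(\xi,x_j(\xi))$, ending on a circle where \eqref{e2} holds;
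\item a disc in the next chart, which closes it.
\end{itemize}
The last disc has area $-\alpha_{j+1}$. Indeed, its boundary is joined to $\gamma_{j+1}$ by a holomorphic annulus if $c_{j+1}\neq0$, and both loops bound holomorphic discs otherwise. Since $\Omega_s\cdot R_j=\alpha_j-\alpha_{j+1}$, the cylinder has area $0$. But its area is $\pm\lambda_j(2\pi i\rho_j+O(\|v\|+|s|))$, which proves the claim.

\smallskip
{\it The bands.} The annuli and the necks now fit together exactly. Define
\[
\Phi_j(t,\xi)=
\begin{cases}
H^j_s(\xi,x_j(\xi)) & \text{if } r\leq|\xi|\leq1/r,\\
U_j(c_j/\xi,\xi) & \text{if } |\xi|\leq 2r \text{ and } |c_j/\xi|\leq2r,\\
U_{j+1}(1/\xi,c_{j+1}\xi) & \text{if } |1/\xi|\leq 2r \text{ and } |c_{j+1}\xi|\leq2r.
\end{cases}
\]
Extend it to the remaining $\xi$ by the relation in a. Finitely many steps suffice, since all $|c_i|<r^2$. The result is holomorphic on $\Delta\times\C^*$, and \eqref{unit} completes the proof of a.

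Write $\Phi_j^*\Omega_s=\varphi_j\,d\theta$, and fix $t$ different from all the $t_i$. By a, $\varphi_{j-1}(t,\xi)=\varphi_j(t,c_j\xi)$. By Cauchy's estimates, the $\varphi_i(t,\cdot)$ are bounded on the unit circle, uniformly in $i$. So $\varphi_j(t,\cdot)$ is bounded on a family of circles whose radii tend to $0$ and to $\infty$, and hence is constant. Its mean on $|\xi|=3r/2$ is the derivative in $t$ of the area in \eqref{e3}, which is $1$. By continuity $\varphi_j\equiv1$. The loop $\gamma_j$ has action $t-t_j$, and $t_j$ is a period. So $\Phi_j$ is a band.

For b, let $i>j$ be the least index with the given value of $t_i$. For $t\neq t_i$ close to $t_i$,
\[
\Phi_j\Big(t,\frac{\eta}{t-t_i}\Big)=\Phi_i\Big(t,\frac{c_i(t)\cdots c_{j+1}(t)}{t-t_i}\,\eta\Big).
\]
The coefficient of $\eta$ on the right is holomorphic and non-zero at $t_i$, so the pole is removable. Zeros are treated in the same way, going backwards along the chain.

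For c, recall that $r$ is small, so the crossing of $\pi$ and $\pi'$ lies inside both annuli. There the curves $\Phi_0(t,\cdot)$ and $\Phi_j(y,\cdot)$ are within $C(|s|+\delta)$ of $A_{00}$ and $D$. For $\delta$ and $s$ small they have a unique intersection near the crossing. It is transverse, and so depends holomorphically on $(t,y)$. This fixes $\delta$.

Suppose d fails. Then there are parameters $s_\nu\to0$, walks, and uncovered points $p_\nu\in X_{s_\nu}$ that converge to some $p\in\cC$. Choose $0\leq j<L$ such that $p$ is interior to $\pi_j$, with coordinate $\xi_0$. For each fixed $i$ one has $t_i\to0$ as $\nu\to\infty$. So \eqref{local} shows that $\Phi_j(0,\xi_0)\to p$. On a small fixed bidisc around $(0,\xi_0)$, the maps $\Phi_j$ are given by one of the three formulas above, and hence form a normal family. Any limit pulls $\Omega_0$ back to $d\theta$, so it is a local biholomorphism. Along a subsequence, the image of $\Phi_j$ therefore contains $p_\nu$, a contradiction.
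\end{proof}

Fix a neighbourhood $\cS$ of $0$ so small that, for $s\in\cS$:
\begin{itemize}
\item proposition \ref{chain} applies, and lemma \ref{discs} applies to its $W$;
\item the sixteen classes $A_{ab}$ are represented by cycles in $W\cap X_s$;
\item the sum of the $|\Omega_s\cdot R|$ over all passages of all the fixed letters is less than $\delta/2$.
\end{itemize}

\subsection{Finding $X$ near the Kummer surface}

From now on $X$ is projective and has dense periods. On any K3 surface, the real and imaginary parts of the $2$-form, followed by a K\"ahler class, orient the positive $3$-planes of $H^2$. Identify $\Lambda$ with $H^2(X_0,\Z)$ by an isometry that respects these orientations. Let $G$ be the identity component of $\mathrm{SO}(\Lambda_\R)$. Let $G_\Z$ be the stabilizer of $\Lambda$ in $G$, and $G(n)$ its principal congruence subgroup of level $n$.

Choose orthogonal vectors $v_1,v_2$ of equal non-zero square in $(\Lambda_0)_\R\cap\kappa^\perp$. For small $\epsilon>0$, the class $\Omega_0+\epsilon(v_1+iv_2)$ is isotropic, so it equals $\Omega_{s_1}$ for some $s_1$ in the interior of $\cS$. It is orthogonal to $\kappa$, and it maps $(\Lambda_0)_\R$ onto $\C$. Rescale $\Omega$ so that $g_1\Omega=\Omega_{s_1}$ for some $g_1\in G$.

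\begin{definition}
A \emph{model} is an element $\gamma\in G_\Z$, together with real numbers $y_1,\dots,y_k>0$, such that:
\begin{enumerate}
\item $\gamma\Omega=\Omega_s$ for some $s\in\cS$;
\item the group $\Omega_s\cdot\Lambda_0=\Omega\cdot\gamma^{-1}\Lambda_0$ is dense in $\C$;
\item the vector $\gamma^{-1}\sum y_i\beta_i$, called the \emph{direction} of the model, lies in $P^\perp$.
\end{enumerate}
\end{definition}

For a model, $\gamma$ is a Hodge isometry $H^2(X)\to H^2(X_s)$ that preserves the positive cones. By the global Torelli theorem \cite[Chapters 7 and 8]{Huy}, it is induced by an isomorphism, after composition with an element of the Weyl group. The Weyl group fixes $\Omega$. So $(X,\Omega)$ is isomorphic to $(X_s,\Omega_s)$.

The following form of Ratner's theorem will be used; see \cite{Rat} and \cite[\S3]{Sha}. \emph{If a unipotent one-parameter subgroup $(u_r)$ of $G$ lies in no proper algebraic $\Q$-subgroup of $\mathrm{SO}(\Lambda)$, then for all $n$ and $r_0$ the set $\{G(n)u_r\mid r\geq r_0\}$ is dense in $G(n)\backslash G$.} The next lemma refines the argument of \cite{Ver} by controlling the direction.

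\begin{lemma}\label{ratner}
Let $\lambda\in\Lambda_\R$ be non-zero and orthogonal to $P$ and to $\NS$. Every coset of every $G(q)$ in $G_\Z$ contains a model whose direction has positive product with $\lambda$.
\end{lemma}

\begin{proof}
{\it Density of the subgroup.} Some four elements of $\Gamma$ generate a dense subgroup. Indeed, take two that are $\R$-independent and a third outside their $\Q$-span. The closure of the group they generate is either $\C$ or a discrete union of parallel lines. In the second case, density of $\Gamma$ gives a fourth element whose transverse coordinate is incommensurable with the spacing of the lines.

Write $\varpi=\mathrm{Re}\,\Omega\wedge\mathrm{Im}\,\Omega$ as $\sum a_\nu\varpi_\nu$, with rational alternating forms $\varpi_\nu$ and $\Q$-independent real numbers $a_\nu$. Let $\Lambda'\subset\Lambda$ have the same rank as $\Lambda_0$. The group $\Omega\cdot\Lambda'$ is not dense if and only if some non-zero element of $P$ is integer-valued on $\Lambda'$. This holds if and only if $\psi\wedge\varpi|_{\Lambda'}=0$ for some non-zero rational linear form $\psi$ on $\Lambda'$. In turn, this means that the linear system
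\[
\psi\wedge\varpi_\nu|_{\Lambda'}=0\qquad\text{for all }\nu
\]
has a non-zero solution. The last condition defines a closed subvariety of the Grassmannian, which is proper by the first paragraph.

The orbit of the non-degenerate subspace $(\Lambda_0)_\C$ under $\mathrm{SO}(\Lambda_\C)$ is Zariski dense in the Grassmannian. So a suitable minor of the system gives an integer polynomial in $\gamma$, not identically zero on $\mathrm{SO}(\Lambda_\C)$, whose non-vanishing implies that $\Omega\cdot\gamma^{-1}\Lambda_0$ is dense. By Borel's density theorem, this polynomial is non-zero at some $\gamma_0$ in the given coset. It is then non-zero on all of $\gamma_0G(n)$, for a large multiple $n$ of $q$.

\smallskip
{\it Choice of a unipotent subgroup.} No proper rational subalgebra $\mathfrak l$ of
\[
\mathfrak{so}(\Lambda_\R)=\Wedge P^\perp\oplus(P\otimes P^\perp)\oplus\Wedge P
\]
contains $\Wedge P^\perp$. Indeed, as a module over $\Wedge P^\perp$, such an $\mathfrak l$ has the form $\Wedge P^\perp\oplus(P'\otimes P^\perp)\oplus\mathfrak a$, with $P'\subset P$ and $\mathfrak a\subset\Wedge P$. If $P'=P$, then $\mathfrak l$ is not proper. If $P'$ is a line, then $\mathfrak a=0$, and the vectors killed by $\mathfrak l$ form a rational line in $P$. If $P'=0$, the vectors killed by $[\mathfrak l,\mathfrak l]$ form the plane $P$, which is then rational. The last two cases are excluded because the periods are dense.

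Let $e\neq0$ lie on the boundary of the positive cone of $P^\perp$, and let $v\in P^\perp$ satisfy $v\cdot e=0$ and $v^2<0$. The endomorphism $N(w)=(w\cdot e)v-(w\cdot v)e$ is nilpotent and kills $P$. The pairs $(e,v)$ form a connected analytic manifold, and the corresponding $N$ span $\Wedge P^\perp$. So each of the countably many proper rational subalgebras contains $N$ only for a nowhere dense set of pairs.

Since $\lambda$ is orthogonal to an ample class $h$, one has $\lambda^2<0$. For a suitable $c>0$, the vector $e=h-c\lambda$ is isotropic and satisfies $\lambda\cdot e>0$. This is the only use of projectivity. By Baire's theorem, one can now choose $(e,v)$ with $\lambda\cdot e>0$ and such that Ratner's theorem applies to $u_r=\exp(rN)$. Note that
\begin{equation}\label{limit}
r^{-2}u_rw\longrightarrow-\tfrac12v^2\,(w\cdot e)\,e\qquad(r\to\infty),
\end{equation}
locally uniformly in $w$. The limit is a positive multiple of $e$ when $w$ is in the positive cone.

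\smallskip
{\it Conclusion.} Let $\mathcal O$ be a small relatively compact open neighbourhood of $g_1$ in $G$. For $g\in\mathcal O$, one has $g\Omega=\Omega_s$ with $s\in\cS$. By the choice of $s_1$, there are $y_i(g)$ close to $1$ such that $\sum y_i(g)\beta_i$ is orthogonal to $\Omega_s$. The vectors $w(g)=g^{-1}\sum y_i(g)\beta_i$ stay in a compact subset of the positive cone of $P^\perp$.

By Ratner's theorem, there are arbitrarily large $r$ and $\gamma\in\gamma_0G(n)$ such that $g=\gamma u_r\in\mathcal O$. Then $\gamma\Omega=g\Omega$. So $\gamma$, with the numbers $y_i(g)$, is a model, and its direction is $u_rw(g)$. By \eqref{limit}, this has positive product with $\lambda$ when $r$ is large.
\end{proof}

A vector $\lambda$ as in the lemma exists, since $P$ is not rational.

\begin{corollary}\label{models}
There are models $\gamma_1,\dots,\gamma_M$ such that $\sum_m\gamma_m^{-1}\Lambda_0=\Lambda$ and such that the sum of their directions lies in $\NS_\R$.
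\end{corollary}

\begin{proof}
Suppose that the $\gamma^{-1}\Lambda_0$, over all models, generate a proper subgroup. Then they are killed by a non-zero homomorphism $\phi:\Lambda\to\Z/q$. Primitive isotropic vectors generate $\Lambda$, and $G_\Z$ is transitive on them by Eichler's criterion \cite[Proposition 3.3]{GHS}. So $\phi(\gamma^{-1}\Lambda_0)\neq0$ for all $\gamma$ in some coset of $G(q)$. This contradicts lemma \ref{ratner}. Finitely many models therefore suffice for the first condition.

By the same lemma, the directions of all models lie in no closed half-space of $P^\perp/\NS_\R$. So they generate this space as a convex cone. Directions can be multiplied by positive numbers. Adding finitely many more models thus brings the sum to $0$ in $P^\perp/\NS_\R$.
\end{proof}

\subsection{The bands of $X$}

Fix these models, with their numbers $y_{mi}$. Put
\[
e_{mi}=\Omega\cdot\gamma_m^{-1}\beta_i,\qquad
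\Gamma_m=\sum_i\Z\, e_{mi},\qquad
\Gamma_m^+=\sum_i\Z_{>0}\,e_{mi}.
\]
Each $\Gamma_m$ is dense in $\C$, and $\sum_m\Gamma_m=\Gamma$.

\begin{lemma}\label{dirichlet}
Given $b_m\in\Gamma_m$ and $\epsilon>0$, there are $d_m$ with $|d_m|<\epsilon$, $\sum_md_m=0$ and $b_m+d_m\in\Gamma_m^+$.
\end{lemma}

\begin{proof}
The vectors $(n_{mi})$ with $\sum n_{mi}\gamma_m^{-1}\beta_i\in\NS_\R$ form a rational subspace that contains $y=(y_{mi})$. By Dirichlet's approximation theorem, this subspace contains integer points $n$ arbitrarily close to $Ny$, for arbitrarily large $N$. Put $d_m=\sum_in_{mi}e_{mi}$. Then $\sum d_m=0$, since $\Omega$ vanishes on $\NS$. Each $d_m$ is small, since $\sum_iy_{mi}e_{mi}=0$. Finally, all the $n_{mi}$ are large and positive, so $b_m+d_m\in\Gamma_m^+$.
\end{proof}

\begin{proposition}\label{bands}
There are bands $\Phi^1,\dots,\Phi^M$ and $\widetilde\Phi$ in $X$, and sets $Z_m,Q_m\subset\Gamma_m\cap\Delta$ that are dense in $\Delta$, with the following properties.
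\begin{enumerate}
\item The points of $Z_m$ are removable zeros of $\Phi^m$, and those of $Q_m$ are removable poles. The same holds for $\widetilde\Phi$ with $Z_1$ and $Q_1$.
\item Given $\tau_m\in\Gamma_m\cap\Delta$ and $\epsilon>0$, there are $\tau_m'\in Q_m$ with $|\tau'_m-\tau_m|<\epsilon$ and $\sum\tau_m'=\sum\tau_m$.
\item There are holomorphic $\xi_1,\xi_2:\Delta^2\to\C^*$ with $\Phi^1(t,\xi_1(t,y))=\widetilde\Phi(y,\xi_2(t,y))$.
\item The image of $\Phi^1$ meets the image of each $\Phi^m$.
\item $\Phi^1$ is the band $\Phi_0$ of a walk in a surface $X_s\simeq X$, $s\in\cS$, to which proposition \ref{chain}.d applies.
\end{enumerate}
\end{proposition}

\begin{proof}
One walk is built for each model, all at the same time. Each begins at index $0$ with the first letter. Enumerate the countably many pairs formed by a tuple $(\tau_m)\in\prod(\Gamma_m\cap\Delta)$ and a rational $\epsilon>0$.

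Suppose that the $m$-th walk has so far reached the value $t_j=p_m\in\Gamma_m\cap\Delta$, and consider the next pair. Apply lemma \ref{dirichlet} to $b_m=\tau_m-p_m$, with $d_m$ so small that $\tau_m+d_m\in\Delta$. Write $b_m+d_m=\sum n_ie_{mi}$ with $n_i>0$, and append $n_i$ copies of the $i$-th letter. Order them so that the vector counting the letters already used stays within $1$, in each coordinate, of the segment from $0$ to $(n_i)$. The walk then arrives at $\tau_m+d_m$. By the last condition on $\cS$, the values $t_j$ met on the way stay within $\delta$ of a segment contained in $\Delta$.

Let $Q_m$ be the set of arrival points. Build the negative half of each walk in the same way, with the signs reversed, and let $Z_m$ be its set of arrival points. Both sets are dense in $\Delta$, and b holds.

All the $|t_j|$ are at most $2\delta$, so proposition \ref{chain} applies. Let $\Phi^m$ be the band $\Phi_0$ of the $m$-th walk, carried to $X$. Let $\widetilde\Phi$ be the band $\Phi_j$ of the first walk, for an index $0<j<L$ with $\pi_j=\pi'$. This gives a, c and e.

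For d, let $W_m\subset X$ be the union of the images of $\Phi_0,\dots,\Phi_{L-1}$ for the $m$-th walk. The cycles in $W_m$ span a subspace of $\Lambda_\R$ of dimension at least $16$. Two such subspaces cannot be orthogonal in dimension $22$. So $W_1$ meets $W_m$. By proposition \ref{chain}.a, the image of $\Phi^m$ is open and dense in $W_m$, and d follows.
\end{proof}

\section{Realizing the approximation}\label{s3}

Fix $(\Sigma,j)$, $K$ and $f$ as in theorem \ref{main}.c. In \S\ref{s31}, $f$ is approximated by a holomorphic curve with holes, whose boundary lies in a band. In \S\ref{s32} the holes are closed approximately. The non-linear equation is solved in \S\ref{s33}, up to one obstruction, which is removed in \S\ref{s34}.

\subsection{Moving the boundary into a band}\label{s31}

From now on a \emph{loop} is the germ of a holomorphic map along the unit circle. A loop $\ell=(t,\xi)$ in $\Delta\times\C^*$ is \emph{regular} if $dt$ vanishes nowhere on the circle.

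A \emph{perforation} of $\Sigma$ is the complement $S$ of finitely many open discs (at least one) with disjoint closures. Each of these \emph{holes} is given as $\{|z|<1\}$, for a holomorphic coordinate $z$ defined near its closure. A map that is holomorphic near $S$ thus has boundary loops.

\begin{lemma}\label{cut}
Let $K'\subsetneq\Sigma$ be a compact domain with smooth boundary. Let $F:\Sigma\to X$ be continuous, and holomorphic in the interior of $K'$. Let $\mathcal U$ be a family of open sets covering $F(\overline{\Sigma\smallsetminus K'})$. Then $F$ can be approximated uniformly on $K'$ by a map $u$, holomorphic near a perforation that contains $K'$ in its interior, such that each boundary loop of $u$ lies in a member of $\mathcal U$.
\end{lemma}

\begin{proof}
Triangulate $\Sigma$ with $K'$ as a subcomplex, so finely that each remaining closed triangle is mapped into a member of $\mathcal U$. Let $K''$ be the union of $K'$ and the $1$-skeleton. Its complement has finitely many components. So $K''$ has the Mergelyan property: continuous functions on $K''$ that are holomorphic in its interior are uniform limits of functions holomorphic near $K''$ (see \cite{FFW}). By \cite[Theorem 1.4]{F1}, the same then holds for maps into any complex manifold.

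Let $u$ be such an approximation of $F|_{K''}$. In each remaining triangle, take as hole a large round subdisc in a uniformizing coordinate.
\end{proof}

\begin{proposition}\label{boundary}
The map $f$ can be approximated uniformly on $K$ by a holomorphic immersion $u$, defined near a perforation $S$ that contains $K$ in its interior, whose boundary loops all have the form $\Phi^1\circ\ell$ with $\ell$ regular.
\end{proposition}

\begin{proof}
Identify $X$ with the surface $X_s$ of proposition \ref{bands}.e, and write $W$ for $W\cap X_s$. Enlarge $K$ to a smoothly bounded domain. As $X$ is simply connected, $f|_K$ extends continuously to $\Sigma$. Lemma \ref{cut} gives a first approximation $u$ on a perforation $S$, with each boundary loop in one of the balls $V$ of lemma \ref{discs}.

\smallskip
{\it Pushing the boundary into $W$.} This is the Riemann--Hilbert deformation of \cite{FG}. Let $H$ be a tube along $u$. Near each hole, take a thin annulus $B=\{1\leq|z|\leq r_2\}$ that misses $K$ and is mapped into $V$. Fix $r_1\in(1,r_2)$, and let $S'$ be $S$ with all the sets $\{|z|<r_1\}$ removed. For $z\in B$ and $x$ small, put
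\[
H_N(z,x)=\Theta\big(H(z,x),z^{-N}\big).
\]
Over $B\cap S'$ this converges to $H$. So there $H_N(z,x)=H(z,x+E_N(z,x))$, where $E_N$ and its derivative in $x$ tend to $0$.

Any function $w$ on the overlaps, continuous and holomorphic in the interior, splits as $w'-w''$. Here $w'$ is a function of the same kind on $S'$, $w''$ is one on the annuli $B$, and both depend linearly and boundedly on $w$. This is the Cousin problem with bounds, see \cite[Chapter 5]{F2}. For large $N$, the equation $w=E_N(z,w'')$ is solved by contraction, with a solution that tends to $0$.

The maps $H(z,w')$ on $S'$ and $H_N(z,w'')$ on the annuli then agree on the overlaps. They define a continuous map on $S$, holomorphic in the interior and close to $u$ on $K$. On each boundary circle it has the form $\Theta(y(z),z^{-N})$ with $y(z)\in V$. Contracting $y$ in $V$ shows that this curve is contractible in $W$. So the new map extends continuously over the holes, with values in $W$.

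\smallskip
{\it Cutting again.} Apply lemma \ref{cut} to this extension, with $K'=S$. For $\mathcal U$, take the images of the open sets on which one of $\Phi_0,\dots,\Phi_{L-1}$ is injective. Call the result $u$ and $S$ once more. Each boundary loop now has the form $\Phi_j(t,\xi)$ with $0\leq j<L$.

Let $H$ be a tube along $u$, and let $\zeta$ be a holomorphic function without critical points near $S$. At each point, the $1$-jet of $z\mapsto H(z,p+\zeta(z)q)$ depends submersively on the small parameter $(p,q)\in\C^4$. By Sard's theorem, a generic choice gives an immersion for which none of the functions $t$ is constant. After a slight change in the radii of the holes, $dt$ has no zero on the boundary circles and $t$ avoids $t_1,\dots,t_{L-1}$ there. By proposition \ref{chain}.a, each boundary loop then equals $\Phi_0\big(t,\xi/(c_1\cdots c_j)(t)\big)$.
\end{proof}

It is enough to prove the conclusion of theorem \ref{main}.c for such a map $u$, which is now fixed.

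\subsection{Grafting and the approximate solution}\label{s32}

\begin{definition}
A \emph{move} goes from a loop $\Phi(t,\xi)$ to a loop $\Phi(t,\xi')$, where $(t,\xi)$ and $(t,\xi')$ are regular loops with the same $t$. It has \emph{type} $m$ if $\Phi=\Phi^m$, and type $1$ if $\Phi=\widetilde\Phi$. Its \emph{jump} is
\[
J=\oint_{(t,\xi)}\theta-\oint_{(t,\xi')}\theta=\frac1{2\pi i}\oint t\;d\log(\xi/\xi').
\]
\end{definition}

\begin{lemma}\label{three}
For any regular loops $\ell$ and $\ell'$, three moves of type $1$ lead from $\Phi^1\circ\ell$ to $\Phi^1\circ\ell'$, with total jump $\oint_\ell\theta-\oint_{\ell'}\theta$.
\end{lemma}

\begin{proof}
Put $\sigma(t,y)=(t,\xi_1(t,y))$ and $\tilde\sigma(t,y)=(y,\xi_2(t,y))$, so that $\Phi^1\circ\sigma=\widetilde\Phi\circ\tilde\sigma$. Let $y(z)=\delta z/2$, and let $t$ and $t'$ be the first coordinates of $\ell$ and $\ell'$. The moves are
\[
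\ell\to\sigma(t,y)\ \text{ in }\Phi^1,\qquad
\tilde\sigma(t,y)\to\tilde\sigma(t',y)\ \text{ in }\widetilde\Phi,\qquad
\sigma(t',y)\to\ell'\ \text{ in }\Phi^1.
\]
The form $\sigma^*\theta-\tilde\sigma^*\theta$ is closed on $\Delta^2$, hence exact. So the sum of the jumps telescopes.
\end{proof}

Let $\ell_*$ be the regular loop $z\mapsto(\delta z/2,1)$. Its image $c_*=\Phi^1\circ\ell_*$ extends to a holomorphic immersion of the unit disc.

\begin{lemma}\label{transfer}
For $m\geq2$ and $J\in\C$, there is a sequence of moves of types $1$ and $m$ that leads from $c_*$ to itself and contains at least one move of type $m$. It can be chosen so that its jumps of type $m$ add up to $J$ and its jumps of type $1$ add up to $-J$.
\end{lemma}

\begin{proof}
Sequences can be repeated, so it suffices to treat small $J$. By proposition \ref{bands}.d, there is a ball in $X$ on which $\Phi^1$ and $\Phi^m$ have local inverses $(t^1,\xi^1)$ and $(t^m,\xi^m)$. Take a holomorphic disc in this ball on which $t^1$ and $t^m$ are both coordinates. Let $c$ be the loop in this disc given by $t^m=\tau+\rho z$, with $\rho>0$ small.

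Multiplying $\xi^m$ by $\exp(J/(\rho z))$ is a move of type $m$ with jump $J$. It leads to a loop $c'$. For small $J$, this loop stays in the ball and $dt^1$ has no zero on it. Join $c_*$ to $c$, and $c'$ to $c_*$, by lemma \ref{three}. The two bands give primitives of $\Omega$ on the ball, and these differ by an exact form. So the jumps of type $1$ add up to $-J$.
\end{proof}

Join each boundary loop of $u$ to $c_*$ by lemma \ref{three}. Modulo $\Gamma$, a jump is the difference of the actions of its two loops. The action of $c_*$ is $0$. So is the sum of the actions of the boundary loops, since together they bound the holomorphic curve $u(S)$. Hence the sum of all the jumps lies in $\Gamma=\sum\Gamma_m$. Append sequences from lemma \ref{transfer} in one of the holes, so that every type occurs and
\begin{equation}\label{jumps}
\text{the sum $J_m$ of all the jumps of type $m$ lies in $\Gamma_m$,}\qquad m=1,\dots,M.
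\end{equation}

Consider a hole with $n$ moves. Choose radii $1=r_0>r_1>\dots>r_n$ so close to $1$ that all the loops involved are defined near $\{r_n\leq|z|\leq1\}$, with $dt\neq0$ there. Assign the $i$-th move to the \emph{layer} $\{r_i\leq|z|\leq r_{i-1}\}$. Assign the immersed disc extending $c_*$ to the \emph{core} $\{|z|\leq r_n\}$. The circles $\{|z|=r_i\}$ are the \emph{seams}. They cut $\Sigma$ into pieces: $S$, the layers and the cores.

\begin{lemma}\label{layer}
Consider a layer, with its move $\Phi(t,\xi)\to\Phi(t,\xi')$ of type $m$, and a small disc $U$ inside it on which $t$ is injective. There are meromorphic functions $\xi_N$ on a fixed neighbourhood of the layer such that:
\begin{enumerate}
\item $\xi_N\to\xi$ uniformly near the outer seam, and $\xi_N\to\xi'$ uniformly near the inner seam;
\item the zeros and poles of $\xi_N$ are simple, with $t\in Z_m$ at the zeros and $t\in Q_m$ at the poles.
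\end{enumerate}
The zeros and poles can all be taken in $U$.
\end{lemma}

\begin{proof}
Take thin closed annuli around the two seams, and a point $p\in U$. On the union of these annuli, the function to be approximated has the form $z^a(z-p)^be^g$, with integers $a,b$ and $g$ holomorphic. By Runge's theorem, $g$ is approximated by a rational function $R$ with poles in $\{0,p,\infty\}$. For large $n$, the function $z^a(z-p)^b(1+R/n)^n$ is then a good approximation, and all its zeros and poles are close to $\{0,p,\infty\}$. Since $Z_m$ and $Q_m$ are dense, an arbitrarily small displacement of those near $p$ gives b.
\end{proof}

By removability, $\Phi(t(z),\xi_N(z)e^{2\pi iv})$ is holomorphic for all $z$ near the layer and all $v\in\C$. Its derivatives inside the layer are not controlled as $N\to\infty$. However, it pulls $\Omega$ back to the \emph{fixed} symplectic form $dt\wedge dv$, and only this form will enter the analysis.

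To make this precise, thicken each piece, slightly enlarged, by a small disc with coordinate $v$. Over $S$ and over the cores, the immersion extends to a local biholomorphism from the thickened piece to $X$: restrict a tube to a holomorphic complement of the tangent line. Give these pieces the pulled-back form. Over a layer, use the form $dt\wedge dv$. Near its two seams, this form is the pull-back of $\Omega$ by the local biholomorphisms $\Phi(t,\xi e^{2\pi iv})$ and $\Phi(t,\xi'e^{2\pi iv})$.

Near each seam, the two adjacent thickened pieces thus have symplectic local biholomorphisms to $X$, which agree on $\{v=0\}$. Use them to glue the pieces. After shrinking, this gives a complex surface $Y$ with a holomorphic symplectic form $\omega$, containing $(\Sigma,j)$ as a smooth curve.

Define smooth maps $\Psi_N:Y\to X$ as follows. Over $S$ and the cores, use the fixed maps above. Over the layers, use $\Phi(t,\xi_Ne^{2\pi iv})$. Near a seam the two candidates converge, with all their derivatives, to the same map. Interpolate between them along short geodesics, with a fixed cut-off function. Then
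\begin{equation}\label{conv}
\Psi_N^*\Omega\longrightarrow\omega\quad\text{in $C^\infty$ on a fixed neighbourhood of $\Sigma$ in $Y$.}
\end{equation}
Near $K$, the map $\Psi_N$ does not depend on $N$, and its restriction to $\Sigma$ is $u$. This construction works for any functions $\xi_N$ that satisfy a and b of lemma \ref{layer}.

\subsection{Solving the non-linear equation}\label{s33}

The next lemma is a form of the classical fact that a curve on a holomorphic symplectic surface persists as long as its period vanishes; compare \cite{Voi}.

\begin{lemma}\label{solve}
Suppose that \eqref{conv} holds and that $\int_\Sigma\Psi_N^*\Omega=0$ for all large $N$. Then there are embeddings $\iota_N:\Sigma\to Y$ converging to the inclusion, and complex structures $j_N\to j$, such that $\Psi_N\circ\iota_N:(\Sigma,j_N)\to X$ is a holomorphic immersion for all large $N$.
\end{lemma}

\begin{proof}
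Identify a neighbourhood of $\Sigma$ smoothly with a disc bundle in its normal bundle. For a small normal section $\nu$ of class $C^{1,1/2}$, put
\[
\mathcal G_N(\nu)=\nu^*\Psi_N^*\Omega,\qquad \mathcal G(\nu)=\nu^*\omega .
\]
By Stokes' theorem and the hypothesis, these maps take values in the Banach space of complex $2$-forms of class $C^{1/2}$ with integral $0$. By \eqref{conv}, $\mathcal G_N\to\mathcal G$ in $C^1$ near $\nu=0$. Moreover $\mathcal G(0)=0$.

Contraction with $\omega$ identifies normal sections with $(1,0)$-forms on $\Sigma$. By Cartan's formula, the derivative of $\mathcal G$ at $0$ is then $d=\bar\partial$. This operator maps $(1,0)$-forms onto the $2$-forms of integral $0$, and it has a bounded right inverse. The implicit function theorem gives $\nu_N\to0$ with $\mathcal G_N(\nu_N)=0$. By elliptic regularity, the $\nu_N$ are smooth and tend to $0$ in $C^\infty$. Let $\iota_N=\nu_N$.

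For large $N$, the form $\Psi_N^*(\Omega\wedge\overline\Omega)$ has no zero, so $\Psi_N$ is a local diffeomorphism. The complex structure that it pulls back is determined by the kernel of $\Psi_N^*\Omega$, and hence converges to that of $Y$. A real $2$-plane on which $\Omega$ vanishes is a complex line. So $\iota_N(\Sigma)$ is a complex curve for the pulled-back structure, and the induced structures $j_N$ tend to $j$.
\end{proof}

\subsection{The remaining obstruction}\label{s34}

It remains to choose the $\xi_N$ so that the total area vanishes. The map $\Psi_N|_\Sigma$ is homotopic to a surface made of the holomorphic pieces and of thin cylinders. These cylinders join the boundary curves $\Phi(t,\xi_N)$ of each layer to their limits $\Phi(t,\xi)$ and $\Phi(t,\xi')$. Only the cylinders have non-zero area, and they can be taken in the band. By Stokes' theorem and the residue theorem, a layer with jump $J$ contributes
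\[
\frac1{2\pi i}\oint_{\text{outer}}t\;d\log\frac{\xi}{\xi_N}
+\frac1{2\pi i}\oint_{\text{inner}}t\;d\log\frac{\xi_N}{\xi'}
\;=\;J-\sum_{\text{zeros of }\xi_N}t+\sum_{\text{poles of }\xi_N}t .
\]
Let $\epsilon_{m,N}$ be the sum of these contributions over the layers of type $m$. The left-hand side shows that $\epsilon_{m,N}\to0$. The right-hand side, together with \eqref{jumps}, shows that $\epsilon_{m,N}\in\Gamma_m$.

\begin{proof}[End of the proof of theorem \ref{main}]
For each $m$, select a layer of type $m$. In its interior, and away from the disc $U$ of lemma \ref{layer}, fix a point $z_m$ with $t(z_m)\in Z_m$. For large $N$, the number $t(z_m)-\epsilon_{m,N}$ lies in $\Gamma_m\cap\Delta$. Proposition \ref{bands}.b gives $\tau_{m,N}\in Q_m$ with
\[
\tau_{m,N}\longrightarrow t(z_m)
\qquad\text{and}\qquad
\sum_m\tau_{m,N}=\sum_m\big(t(z_m)-\epsilon_{m,N}\big).
\]
Let $z_{m,N}\to z_m$ be points with $t(z_{m,N})=\tau_{m,N}$. In the selected layer, multiply $\xi_N$ by $(z-z_m)/(z-z_{m,N})$.

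Properties a and b of lemma \ref{layer} still hold, and so does \eqref{conv}. The total area has become
\[
\int_\Sigma\Psi_N^*\Omega=\sum_m\big(\epsilon_{m,N}-t(z_m)+\tau_{m,N}\big)=0 .
\]
Lemma \ref{solve} now gives holomorphic immersions $\Psi_N\circ\iota_N:(\Sigma,j_N)\to X$ with $j_N\to j$. Near $K$ the map $\Psi_N$ is independent of $N$, so these immersions converge to $u$ uniformly on $K$. By proposition \ref{boundary}, $u$ was arbitrarily close to $f$ on $K$. This proves a $\Rightarrow$ c.
\end{proof}

\begin{thebibliography}{DGX}
\small

\bibitem[AF]{AF} A.~Alarc\'on and F.~Forstneri\v c, \emph{Oka-1 manifolds}, Math. Z. (2025).

\bibitem[Bal]{Bal} J.~Baltes, \emph{Singular rational curves on elliptic K3 surfaces}, arXiv:2111.07808.

\bibitem[BW]{BW} O.~Benoist and O.~Wittenberg, \emph{The tight approximation property}, J. Reine Angew. Math. 776 (2021).

\bibitem[BHT]{BHT} F.~Bogomolov, B.~Hassett and Y.~Tschinkel, \emph{Constructing rational curves on K3 surfaces}, Duke Math. J. 157 (2011).

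\bibitem[CGL]{CGL} X.~Chen, F.~Gounelas and C.~Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).

\bibitem[CL]{CL} X.~Chen and J.~D.~Lewis, \emph{Density of rational curves on K3 surfaces}, Math. Ann. 356 (2013).

\bibitem[DS]{DS} T.~Dedieu and E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. 61 (2017).

\bibitem[DGX]{DGX} Y.-H.~Du, B.~Guo and S.-Y.~Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[FFW]{FFW} J.~E.~Forn\ae ss, F.~Forstneri\v c and E.~F.~Wold, \emph{Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and Mergelyan}, in Advancements in Complex Analysis, Springer, 2020.

\bibitem[F1]{F1} F.~Forstneri\v c, \emph{Mergelyan's and Arakelian's theorems for manifold-valued maps}, Mosc. Math. J. 19 (2019).

\bibitem[F2]{F2} F.~Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

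\bibitem[FG]{FG} F.~Forstneri\v c and J.~Globevnik, \emph{Discs in pseudoconvex domains}, Comment. Math. Helv. 67 (1992).

\bibitem[FL]{FL} F.~Forstneri\v c and F.~L\'arusson, \emph{Oka-1 manifolds: new examples and properties}, Math. Z. (2025).

\bibitem[Gou]{Gou} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).

\bibitem[GHS]{GHS} V.~Gritsenko, K.~Hulek and G.~K.~Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, J. Algebra 322 (2009).

\bibitem[Huy]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[KLV]{KLV} L.~Kamenova, S.~Lu and M.~Verbitsky, \emph{Kobayashi pseudometric on hyperk\"ahler manifolds}, J. London Math. Soc. 90 (2014).

\bibitem[OAI]{OAI} OpenAI, \emph{Every complex K3 surface is Oka}, preprint, September 2026, github.com/openai/math.

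\bibitem[Rat]{Rat} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[RS]{RS} J.~Robbin and D.~Salamon, \emph{A construction of the Deligne--Mumford orbifold}, J. Eur. Math. Soc. 8 (2006).

\bibitem[Sha]{Sha} N.~A.~Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous spaces}, Math. Ann. 289 (1991).

\bibitem[Siu]{Siu} Y.-T.~Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976).

\bibitem[Ver]{Ver} M.~Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015); erratum, arXiv:1708.05802.

\bibitem[Voi]{Voi} C.~Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex Projective Geometry, Cambridge University Press, 1992.

\bibitem[XZ]{XZ} S.-Y.~Xie and S.~Zhao, \emph{Periods of Oka K3 surfaces are dense}, arXiv:2608.24392.

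\end{thebibliography}

\end{document}
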